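\documentclass[12pt]{amsart}
\usepackage{amssymb,tikz}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Def}[equation]{Definition}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Length}{\operatorname{Length}}

\title{Uniqueness and multiplicity of blowups for network flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective uniqueness theorem for the curvature flow of planar networks.
It shows that blowups are always unique. We also show that the multiplicity one
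conjecture for this flow is false.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{network} is a finite collection of smooth immersed compact curves in $\RR^2$,
called edges. Each end of an edge is either an \emph{endpoint} of the network or one of
three ends that meet at angles of $120^\circ$ at a \emph{junction}. Closed edges are
allowed, and edges may cross unless we say that the network is embedded. In a
\emph{network flow} $N_s$, $s\in[0,T)$, the edges move by curvature, the angles at the
junctions are preserved and the endpoints are fixed. This is the standard model for grain
boundaries in the plane. Our flows are smooth for $s>0$ and continuous in $C^1$ at $s=0$.

To study the flow near $(x_0,T)$, one considers the rescaled flow
\begin{align}\label{e:rescale}
 \Sigma_t=\frac{N_s-x_0}{\sqrt{T-s}}\,,\qquad t=-\log (T-s)\,.
\end{align}
A \emph{blowup} is a limit of $\Sigma_{t_j}$, as Radon measures, with $t_j\to\infty$. By
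Huisken's monotonicity formula, \cite{H,MNT}, blowups are shrinkers. They are usually
non-compact. They can also be degenerate: edges may shrink to points and, a priori, several
edges may converge to the same curve. The theory of singularities developed by Mantegazza,
Novaga, Pluda and Schulze, \cite{MNPS}, is conditional on two conjectures:
\begin{enumerate}
\item[(U)] The blowup does not depend on the sequence $t_j$.
\item[(M1)] Every blowup of an embedded network flow, with endpoints on the boundary of a
convex domain, has multiplicity one.
\end{enumerate}
We will see that the first is true and the second is false.

\begin{Thm}\label{t:unique}
For every network flow on $[0,T)$, $T<\infty$, and every $x_0\in\RR^2$, the rescaled flow
$\Sigma_t$ converges as Radon measures when $t\to\infty$.
\end{Thm}

Nothing is assumed here about embeddedness, multiplicity or the rate of blowup of the
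curvature. For instance, the theorem covers all singularities of closed immersed plane curves.

\begin{Thm}\label{t:two}
There is an embedded network flow in a disk, with six junctions and four endpoints on the
boundary circle, whose blowup at the center at the first singular time contains two rays of
multiplicity two.
\end{Thm}

The blowup in Theorem \ref{t:two} is the sum of a shrinking lens and the line through its
tips; see Figure \ref{f:net}. The initial network is explicit and has two reflection
symmetries. We make no claim about generic initial networks.

\begin{figure}[ht]
\begin{tikzpicture}[scale=.95]
\foreach \a in {1,-1}{\foreach \b in {1,-1}{
 \begin{scope}[xscale=\a,yscale=\b]
  \draw (0,0)--(1.45,0)--(1.6,.26)--(3.1,.26);
  \draw (1.6,.26) to[out=120,in=0] (0,1.08);
 \end{scope}
 \begin{scope}[xshift=7.4cm,xscale=\a,yscale=\b]
  \draw (0,0)--(1.69,0) to[out=120,in=0] (0,.86);
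  \draw[line width=1.6pt] (1.69,0)--(3.1,0);
 \end{scope}}}
\node at (1.2,.22) {\scriptsize $P$};
\node at (1.8,.5) {\scriptsize $Q$};
\node at (9.8,.28) {\scriptsize $2$};
\node at (5,.28) {\scriptsize $2$};
\end{tikzpicture}
\caption{The initial network and its blowup $\cS$.}\label{f:net}
\end{figure}

Conjecture (M1) holds for networks with at most two junctions, see \cite{MNT,MNPS}, and its
analog for embedded surfaces in $\RR^3$ is a theorem of Bamler and Kleiner, \cite{BK}.
Degenerate shrinkers with two bounded regions were studied by Chang and Lue, \cite{CL}; what
is new in Theorem \ref{t:two} is that an embedded flow reaches a shrinker with multiplicity.
The closest result to Theorem \ref{t:unique} that we know of is due to Pluda and Pozzetta,
\cite{PP}, who proved (U) for compact nondegenerate blowups. For mean curvature flow,
uniqueness is known for compact, cylindrical and asymptotically conical blowups,
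\cite{S,CM1,CS}, and a recent preprint, \cite{O}, proves it at the first singular time of
closed embedded surfaces. In all of these results the blowup has multiplicity one.

\vskip1mm
Our approach comes from Colding and Minicozzi, \cite{CM2}. They observed that a Lojasiewicz
inequality which holds on both sides of a critical level bounds the distance that a flow
travels, however long it runs. To state the version for networks, set
$\rho(x)=\exp(-|x|^2/4)$ for $x$ in $\RR$ or $\RR^2$. Let $\bk$ be the curvature vector and
$\phi=\bk+x^\perp/2$ the normal velocity of the rescaled flow. Define
\begin{align}
 F(\Sigma)&=\int_\Sigma\rho+\sum_z\Big(\rho(z)+\int_{|z|}^\infty\rho\Big)\,,\label{e:F}\\
 \dist(\Sigma,\Sigma')&=\sup\Big\{\int_\Sigma\zeta\,\rho-\int_{\Sigma'}\zeta\,\rho\ :\
 |\zeta|+|\nabla\zeta|\le1\Big\}\,.
\end{align}
Here and below, sums over $z$ are over the endpoints other than the origin. Let
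$\cN(\Lambda)$ be the set of networks with at most $\Lambda$ edges and
$\Length(\Sigma\cap B_r)\le\Lambda\, r$ for all $r\ge1$.

\begin{Thm}\label{t:close}
Given $\Lambda$, there are $C,\eta>0$ with the following property. Let
$\Sigma_t\in\cN(\Lambda)$, $t\in[t_1,t_2]$, be a rescaled network flow with no endpoints in
$B_2\setminus\{0\}$. If $F(\Sigma_{t_1})-F(\Sigma_{t_2})\le\gamma$ with $0<\gamma\le\frac12$, then
\begin{align}
 \dist(\Sigma_t,\Sigma_{t_1})\le C\,|\log\gamma|^{-\eta}\qquad\text{for all }t\in[t_1,t_2]\,.
\end{align}
\end{Thm}

The flow is not assumed to start near a shrinker. All three theorems use a Lojasiewicz
inequality, Theorem \ref{t:loj}, that holds near every degenerate shrinker. The main difficulty
in proving it comes from rays of higher multiplicity, whose strands can join up far from the
origin. We will show that this can only pull the strands toward each other, and that this sign
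is enough.

\section{Model case}

We begin with two finite dimensional lemmas. The first is the effective length bound of
\cite{CM2}, with the power replaced by a logarithmic gain in the manner of Kurdyka, \cite{K}.
As in \cite{CM2}, the function may cross a critical level.

\begin{Lem}\label{l:length}
Let $K\ge1$, let $\cD\subset[0,K]$ be finite and nonempty, and let $\eta>0$ and
$0<\delta_0<\frac13$. Suppose that $F:[t_1,t_2]\to[0,K]$ is $C^1$, that $\delta(t)\ge0$ is
continuous, that $F'\le-\delta^2$, and that
\begin{align}
 \dist(F,\cD)\le\delta\,|\log\delta|^{-1-\eta}\qquad\text{whenever }0<\delta\le\delta_0\,.
\end{align}
If $F(t_1)-F(t_2)\le\gamma\le\frac12$, then $\int_{t_1}^{t_2}\delta\le C\,|\log\gamma|^{-\eta}$,
where $C=C(K,\cD,\eta,\delta_0)$.
\end{Lem}

\begin{proof}
Set $\Omega(u)=u\,\log^{1+\eta}(K'/u)$, with $K'$ so large that $\Omega$ is increasing on
$(0,K]$. Since $F$ is monotone, there are only finitely many times where $F\in\cD$ and $\delta>0$.
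At any other time with $\delta>0$, put $u=\dist(F,\cD)$. We claim that $\delta\ge c\,\Omega(u)$.
This is clear if $\delta\ge\min\{\delta_0,\sqrt u\}$. Otherwise $u\le\delta_0$ and
$|\log\delta|\ge\frac12|\log u|$, and it follows from the hypothesis.

Thus $\delta\le-C\,F'/\Omega(u)$ at these times, and
\begin{align*}
 \int_{t_1}^{t_2}\delta\le C\sum_{a\in\cD}\int_{F(t_2)}^{F(t_1)}\frac{dv}{\Omega(|v-a|)}
 \le 2\,C\,|\cD|\int_0^\gamma\frac{du}{\Omega(u)}\le C'\,|\log\gamma|^{-\eta}\,.
\end{align*}
\end{proof}

We will use three classical facts from analytic geometry, \cite{L,BM}.
\begin{itemize}
\item If $f$ is analytic near $b_0$, then $|f-f(b_0)|\le C\,|df|^{1+\beta}$ near $b_0$ for
some $\beta\in(0,1]$.
\item Each point in the closure of a semianalytic set $Y$ is the value at $u=0$ of an analytic
curve that lies in $Y$ for small $u>0$.
\item If $q$ and $\epsilon$ are analytic near a compact semianalytic set, and $q$ vanishes at
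each point of the set where $\epsilon$ does, then $|q|\le C\,|\epsilon|^{\sigma}$ on the set
for some $\sigma>0$.
\end{itemize}

In the second lemma, $f$ will be the energy of the compact part of a network, the $g_i$ will be
angles between neighboring strands, and the $S_i$ will be the forces that pull them together.

\begin{Lem}\label{l:pull}
Let $f,g_1,\dots,g_p$ be analytic near a closed ball $B\subset\RR^n$. There are
$\sigma,\epsilon_0\in(0,1)$ so that if $0<\epsilon\le\epsilon_0$ and $S_i\in[0,1]$, then
\begin{align}\label{e:pull}
 \sum_i S_i\,g_i\le\epsilon^{\sigma}\,\Big|df+\sum_i S_i\,dg_i\Big|+\frac{|f|}{\epsilon}
\end{align}
at every point of $B$ where $0\le g_i\le\epsilon$ for all $i$.
\end{Lem}

\begin{proof}
Write $G=\sum S_i\,g_i$ and $H=|df+\sum S_i\,dg_i|$. Let $Y$ be the semianalytic set of
$(b,S,\epsilon,q)\in B\times[0,1]^p\times(0,1]^2$ where
\begin{align}
 0\le g_i\le\epsilon\,,\qquad G>0\,,\qquad |f|\le\epsilon\,G\,,\qquad q\,H\le G\,.
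\end{align}
Suppose that $\overline Y$ has a point with $\epsilon=0$ and $q>0$. Approach it along an
analytic curve in $Y$, with parameter $u\downarrow0$. On this curve, $f$ and the $g_i$ are
analytic functions of $u$ that vanish at $0$, and $g_i\ge0$. Hence, for small $u$, we have
$u\,g_i'\ge g_i/2$ and $|u\,f'|\le C\,|f|=o(G)$. This gives
\begin{align}
 \frac G2-o(G)\le u\,\Big(f'+\sum_i S_i\,g_i'\Big)\le C\,u\,H=o(G)\,,
\end{align}
which is impossible. Thus $q$ vanishes on $\overline Y\cap\{\epsilon=0\}$, and there are
$\sigma,\epsilon_0$ so that $q<\epsilon^\sigma$ on $Y\cap\{\epsilon\le\epsilon_0\}$. If
\eqref{e:pull} failed, then $(b,S,\epsilon,\epsilon^\sigma)$ would lie in this set.
\end{proof}

\section{A Lojasiewicz inequality for networks}

We measure the failure of $\Sigma$ to be a shrinker by
\begin{align}
 \delta(\Sigma)^2=\int_\Sigma|\phi|^2\,\rho+\sum_z\rho(z)\,.
\end{align}

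\begin{Thm}\label{t:loj}
Given $\Lambda$, there are a finite set $\cD$ and $\eta,\delta_0>0$ so that if
$\Sigma\in\cN(\Lambda)$, $0<\delta\le\delta_0$ and $\delta(\Sigma)\le\delta$, then
\begin{align}
 \dist(F(\Sigma),\cD)\le\delta\,|\log\delta|^{-1-\eta}\,.
\end{align}
\end{Thm}

The theorem will follow from a statement about sequences.

\begin{Pro}\label{p:seq}
Suppose that $\Sigma_j\in\cN(\Lambda)$, that $\delta(\Sigma_j)\le\delta_j$ with $0<\delta_j\to0$, and that
$F(\Sigma_j)\to F_\infty$. Then there is $\eta>0$ so that
$|F(\Sigma_j)-F_\infty|\le\delta_j\,|\log\delta_j|^{-1-\eta}$ along a subsequence.
\end{Pro}

\begin{proof}[Proof of Theorem \ref{t:loj}]
Let $\cD$ be the set of all limits $F_\infty$ as in the proposition. It is bounded, and it
contains $0$ because of the empty network. If it were infinite, then there would be
$F^j\in\cD$ converging to some $F_\infty$ with $\delta_j:=|F^j-F_\infty|/2>0$. Choose $\Sigma_j$
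with $\delta(\Sigma_j)\le\delta_j$ and $|F(\Sigma_j)-F^j|\le\delta_j$. Then
$|F(\Sigma_j)-F_\infty|\ge\delta_j$, contradicting the proposition. So $\cD$ is finite.

If the theorem failed with $\eta=\delta_0=1/j$ for every $j$, then a subsequence of the
counterexamples would have $F(\Sigma_j)\to F_\infty\in\cD$. This again contradicts the
proposition.
\end{proof}

The rest of this section proves Proposition \ref{p:seq}. We drop the index $j$ and pass to
subsequences freely. Constants in $\lesssim$ and $O(\cdot)$ may depend on the sequence, but
not on $j$.

Let $(r,\vartheta)$ be polar coordinates, $J$ the rotation by $90^\circ$, $e$ a unit tangent
to $\Sigma$, and $\alpha$ the angle between $e$ and $x$. For a vector field $X$ on a part
$\Sigma'$ of $\Sigma$, the first variation formula is
\begin{align}\label{e:first}
 \int_{\Sigma'}\Big(\operatorname{div}_\Sigma X-\frac{\langle x,X\rangle}2\Big)\,\rho
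 =-\int_{\Sigma'}\langle\phi,X\rangle\,\rho+\sum_{\partial\Sigma'}\langle X,e\rangle\,\rho\,,
\end{align}
where $e$ points out of $\Sigma'$. The junctions do not contribute, since the three tangents
add up to zero.

\subsection{The compact part}

The \emph{torque} of an oriented edge is the function $c=\rho\,\langle Jx,e\rangle$, so that
$|c|=r\,\rho\,|\sin\alpha|$. Its derivative in arclength is $\rho\,\langle Jx,\phi\rangle$. By
the Cauchy-Schwarz inequality,
\begin{align}\label{e:torque}
 c\text{ varies by }O(\delta)\text{ along each edge.}
\end{align}
We may thus assume that $c$ converges to a constant on each edge. If this constant is not
zero, then the edge stays in a bounded set, since $|c|\le r\,\rho$. Fix $R_0\ge3$ so that all of
these edges lie in $B_{R_0-1}$. On the other edges, $\sin\alpha\to0$ locally uniformly away from
the origin. In particular,
\begin{align}
 W:=\int_{\Sigma\setminus B_{R_0}}\sin^2\alpha\ \rho\to0\,.
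\end{align}
At a junction, one of the three edges has $|\sin\alpha|\ge\frac12$. So there are no junctions
near $\partial B_{R_0}$, and $\Sigma$ crosses this circle almost orthogonally in a bounded
number $m$ of points. We may assume that $m$ is fixed. Let $a_1,\dots,a_m$ be the polar angles
of these points, and let $c_1,\dots,c_m$ be the torques there, with $e$ pointing out of
$B_{R_0}$. After doubling $\delta$ and making a perturbation that changes $F$ by at most
$\delta^2$, the points are distinct.

Next, we describe $\Sigma\cap B_{R_0}$ by an analytic function. The direction of each edge is
one of the variables, which is why short edges cause no trouble.

\begin{Lem}\label{l:core}
There are points $b=b_j\to b_\infty$ in some $\RR^n$, with $a_1,\dots,a_m$ among their
coordinates, and an analytic function $f$ near $b_\infty$, independent of $j$, so that
\begin{align}\label{e:core}
 \int_{\Sigma\cap B_{R_0}}\rho=f(b)+O(\delta^2)\,,\qquad
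 df(b)=\sum_{i=1}^m c_i\,da_i+O(\delta)\,.
\end{align}
\end{Lem}

\begin{proof}
Work in the analytic metric $\rho^2\,|dx|^2$, in which the length of a curve is $\int\rho$. Cut
$\Sigma\cap\overline{B_{R_0}}$ into a bounded number of arcs, each shorter than half the
injectivity radius on $\overline{B_{R_0}}$. We may assume that the resulting graph is
independent of $j$. To an arc from $p$ to $q$ with initial unit tangent $u$, assign
\begin{align}
 G(p,u,q)=\langle u,\exp_p^{-1}q\rangle\,.
\end{align}
This is analytic in $p$, $q$ and the angle of $u$, also where $p=q$. We have
$G\le\dist(p,q)$, with equality when $q=\exp_p(\ell u)$ for some small $\ell>0$. At such points,
$dG$ is therefore the first variation of the distance. That is, $dG$ is the pairing of the final unit
tangent with $dq$, minus the pairing of $u$ with $dp$.

Our arc has total geodesic curvature $\int|\phi|=O(\delta)$. By Gronwall's inequality, it is
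$O(\delta)$-close in $C^1$ to the geodesic with the same initial data and length. Hence, in
Euclidean terms,
\begin{align}\label{e:dG}
 dG=\rho(q)\,\langle e,dq\rangle-\rho(p)\,\langle e,dp\rangle+O(\delta)\,.
\end{align}
In normal coordinates $(y_1,y_2)$ at $p$ with $u=\partial_1$, we have $G(p,u,\cdot)=y_1$, and
$|\nabla y_1|=1+O(y_2^2)$ by the Gauss lemma. Along the arc, both $y_2$ and the angle between
$\nabla y_1$ and the tangent are $O(\delta)$. So the length of the arc is $G+O(\delta^2)$.

Let $f$ be the sum of the functions $G$ over all arcs. Its variables are the angles of the
vectors $u$, the $a_i$, and the positions of the vertices inside $B_{R_0}$, except that an
endpoint at the origin is held fixed. At each variable interior vertex, the terms from
\eqref{e:dG} cancel. At a vertex on $\partial B_{R_0}$, they give $c_i\,da_i$.
\end{proof}

\subsection{The strands}

Let $\beta\in(0,1]$ be a Lojasiewicz exponent for $f$ at $b_\infty$, and set
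\begin{align}
 \kappa=\beta/20\,,\qquad w=W+\delta\,,\qquad L=|\log w|\,.
\end{align}
Define $R_1<R_2$ by $\rho(R_1)=w^{1-\kappa}$ and $\rho(R_2)=w^{3/2}$. Both are comparable to
$\sqrt L$. Every endpoint $z\ne0$ has $\rho(z)\le w^2$, so it lies outside $B_{1.1R_2}$.

\begin{Lem}\label{l:strands}
We have $|c_i|\lesssim w^{1-2\kappa}$. On $\Sigma\cap\{R_0\le r\le R_1/2\}$,
\begin{align}\label{e:inner}
 |\sin\alpha|\lesssim w^{1/2}\qquad\text{and}\qquad\int\sin^2\alpha\ \rho\lesssim w^{3/2}\,.
\end{align}
Moreover, the set $Z$ of polar angles of points in $\Sigma\cap\{R_0\le r\le R_2\}$ has measure
$|Z|\lesssim L^{-1/2}$.
\end{Lem}

\begin{proof}
On $\Sigma\cap\{R_0\le r\le R_1\}$, we have the unweighted bounds $\int\sin^2\alpha\le w^\kappa$
and $\int|\phi|^2\le w$. Since $|\bk|\le|\phi|+r\,|\sin\alpha|$, the total curvature of this
part tends to zero.

We claim that $|\sin\alpha|\le\frac14$ for $R_0\le r\le R_1-1$. If this fails at points $x=x_j$,
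then $|x|\to\infty$. Set $v=Jx/|x|$ and leave $x$ in the direction where
$\langle e,v\rangle>\frac14$. At each junction, continue on an edge with
$\langle e,v\rangle\ge\frac12$. Since the total curvature is small, this gives a path of length
one on which $\langle e,v\rangle\ge\frac14-o(1)$. The path never repeats itself, and
$|\sin\alpha|\ge\frac15$ on it. This contradicts $\int\sin^2\alpha\to0$.

Thus $\Sigma\cap\{R_0\le r\le R_1-1\}$ has no junctions and consists of $m$ arcs joining the two
circles. At their outer ends, $|c|\le R_1\,\rho(R_1-1)\lesssim w^{1-2\kappa}$. By
\eqref{e:torque}, the same bound holds along the arcs. Since $\rho\ge w^{1/4}$ for $r\le R_1/2$ and
$\kappa\le\frac1{20}$, this gives \eqref{e:inner}.

For the last claim, let $0\le\chi(r)\le1$ equal $1$ on $[R_1/2,R_2]$, be supported in
$[R_1/4,1.05\,R_2]$, and satisfy $|\chi'|\lesssim1/R_1$. For $X=\chi\,x/r$, the identity
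$\int\operatorname{div}_\Sigma X=-\int\langle\bk,X\rangle$ reads
\begin{align}
 \int_\Sigma\chi\,\Big(\frac r2-\frac1r\Big)\sin^2\alpha
 =\int_\Sigma\chi'\cos^2\alpha+\int_\Sigma\langle\phi,X\rangle\,.
\end{align}
The first term on the right is bounded. The second is $O(R_1^{1/2}\,\delta\,w^{-7/8})=o(1)$, since
$\rho\ge w^{7/4}$ on the support of $\chi$. Hence $\int\sin^2\alpha\lesssim1/R_1$ on
$\Sigma\cap\{R_1/2\le r\le R_2\}$. By the Cauchy-Schwarz inequality,
$\int|d\vartheta|=\int|\sin\alpha|/r\lesssim1/R_1$ there. By \eqref{e:inner}, the same bound holds
on $\Sigma\cap\{R_0\le r\le R_1/2\}$.
\end{proof}

By \eqref{e:core} and the lemma, $|df(b)|\lesssim w^{1-2\kappa}$. The choice of $\kappa$ then gives
\begin{align}\label{e:fsmall}
 |f(b)-f(b_\infty)|\lesssim w^{1+2\kappa}\,.
\end{align}

To estimate the rest of $F$, set $\psi(r)=\rho(r)^{-1}\int_r^\infty\rho$. Then
$\psi'-r\psi/2=-1$ and $2/r-4/r^3\le\psi\le2/r$, so $0\le\psi/r-\psi'\le4/r^2$. Applying
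\eqref{e:first} to $X=\psi\,x/r$ outside $B_{R_0}$ gives
\begin{align}
 \int_{\Sigma\setminus B_{R_0}}\rho=\sum_{i=1}^m\cos\alpha_i\int_{R_0}^\infty\rho
 +\int_{\Sigma\setminus B_{R_0}}\Big(\frac\psi r-\psi'\Big)\sin^2\alpha\ \rho
 +O(\delta\sqrt W+\delta^2)\,,
\end{align}
where $\alpha_i$ is the angle at the $i$-th crossing and $1-\cos\alpha_i\lesssim c_i^2$. Split
the last integral at $r=R_1/2$ and use \eqref{e:inner}; it is $O(w^{3/2}+W/L)$. Together with
\eqref{e:core} and \eqref{e:fsmall}, this shows that
$F_\infty=f(b_\infty)+m\int_{R_0}^\infty\rho$ and
\begin{align}\label{e:FW}
 |F(\Sigma)-F_\infty|\lesssim w^{1+2\kappa}+\frac WL\,.
\end{align}

\subsection{The strands attract}

It remains to bound $W$. Fix a constant multiple $\epsilon$ of $L^{-1/2}$ with $|Z|<\epsilon$,
and set $\delta'=\delta+w^{4/3}$. The length bound gives
\begin{align}\label{e:tail}
 \frac1\epsilon\int_{\Sigma\setminus B_{R_2}}\rho\lesssim L\,w^{3/2}\lesssim w^{4/3}\,.
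\end{align}
If $\zeta$ is a smooth function on the circle, then $X=\zeta(\vartheta)\,Jx$ has
$\operatorname{div}_\Sigma X=\zeta'\sin^2\alpha$ and $\langle x,X\rangle=0$. So \eqref{e:first}
gives
\begin{align}\label{e:angular}
 \int_{\Sigma\setminus B_{R_0}}\zeta'(\vartheta)\,\sin^2\alpha\ \rho
 =-\sum_{i=1}^mc_i\,\zeta(a_i)+O(\delta\,\sup|\zeta|)\,.
\end{align}
Order the angles so that $a_1<\dots<a_m<a_{m+1}:=a_1+2\pi$, with the last gap the largest, and set
\begin{align}
 g_i=a_{i+1}-a_i\,,\qquad S_i=c_1+\dots+c_i\,,\qquad I=\{i\,:\,g_i<2\epsilon\text{ and }S_i>0\}\,.
\end{align}
We may assume that the order and $I$ are independent of $j$. Note that $g_m\ge2\pi/m$, so
$m\notin I$. If $m=0$, then all of the sums below are empty.

\begin{Lem}\label{l:attract}
If $i\notin I$, then $|S_i|\lesssim\delta'$. Moreover,
\begin{align}\label{e:Wbound}
 W\le\sum_{i\in I}S_i\,g_i+O(\epsilon\,\delta+w^{4/3})\,.
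\end{align}
\end{Lem}

\begin{proof}
Taking $\zeta=1$ in \eqref{e:angular} gives $S_m=O(\delta)$. For $i<m$, take $\zeta$ equal to $1$
on $[a_1,a_i]$, non-increasing on $[a_i,a_{i+1}]$, equal to $0$ on $[a_{i+1},a_m]$, and
non-decreasing on $[a_m,a_{m+1}]$. Since $Z$ is compact and $|Z|<\epsilon$, on any gap of length at
least $2\epsilon$ we can arrange that $\zeta'=0$ on $Z$ and $|\zeta'|\lesssim1/\epsilon$. By
\eqref{e:tail}, such a gap contributes $O(w^{4/3})$ to the left side of \eqref{e:angular}. This
applies to the last gap, and the contribution of the $i$-th gap is never positive. Hence
$S_i\ge-C\,\delta'$ for all $i$, and $|S_i|\lesssim\delta'$ if $g_i\ge2\epsilon$. This proves
the first claim.

Next, take $\zeta$ with $\zeta'=1$ on $Z$, $|\zeta'|\le1$ and $|\zeta|\lesssim\epsilon$. The left
side of \eqref{e:angular} is then $W+O(w^{4/3})$. Summation by parts gives
\begin{align}
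 -\sum_{i=1}^mc_i\,\zeta(a_i)=\sum_{i<m}S_i\,\big(\zeta(a_{i+1})-\zeta(a_i)\big)-S_m\,\zeta(a_m)
 \le\sum_{i\in I}S_i\,g_i+O(\epsilon\,\delta')\,,
\end{align}
and \eqref{e:Wbound} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:seq}]
Summing by parts in \eqref{e:core} and using Lemma \ref{l:attract}, we get
\begin{align}
 \Big|df(b)+\sum_{i\in I}S_i\,dg_i\Big|\lesssim\delta'\,.
\end{align}
Apply Lemma \ref{l:pull} to $f-f(b_\infty)$ and the $g_i$, $i\in I$, with $2\epsilon$ in place of
$\epsilon$. By \eqref{e:fsmall} and \eqref{e:Wbound},
\begin{align}
 W\lesssim\epsilon^\sigma\,\delta'+\frac{w^{1+2\kappa}}\epsilon+\epsilon\,\delta+w^{4/3}
 \lesssim L^{-\sigma/2}\,\delta+w^{1+\kappa}\,.
\end{align}
Since $w=W+\delta\to0$, it follows that $w\le2\,\delta$ for large $j$, and then that
$W\lesssim\delta\,|\log\delta|^{-\sigma/2}$. Inserting this in \eqref{e:FW} proves the
proposition for any $\eta<\sigma/2$.
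\end{proof}

\section{A stable shrinker with multiplicity two}

In this section, we construct the shrinker $\cS$ of Figure \ref{f:net}. We then show that it is a
strict local minimum of $F$ among symmetric networks of that shape with the same enclosed area.
Points in the plane are now written $(x,y)$.

\subsection{The lens}

The shrinking lens is well known, see \cite{Sc}. We construct it again because we need two
numerical bounds.

\begin{Lem}\label{l:lens}
There is a convex arc $\Gamma$ in the first quadrant with $\phi=0$ that leaves the $y$-axis
horizontally and meets the $x$-axis at a point $(q_0,0)$ with slope $-\sqrt3$. The region under
$\Gamma$ has area $\pi/3$. Its curvature $k$ and its tip satisfy
\begin{align}
 k>\frac13\qquad\text{and}\qquad q_0^2>2\,.
\end{align}
\end{Lem}

\begin{proof}
Parametrize by the outer normal $(\sin\omega,\cos\omega)$, $0\le\omega\le\pi/3$, and let
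$p(\omega)$ be the support function. The equation $\phi=0$ says that $k=p/2$, that is,
\begin{align}
 p''+p=\frac2p\,.
\end{align}
Take $p'(0)=0$ and $p(0)=p_0\in[\frac23,\sqrt2]$. Since $(p')^2+p^2-4\log p$ is constant, the
solution exists for all $\omega$ and $p\ge p_0$. The final height of the arc is
\begin{align}
 p_0-\int_0^{\pi/3}\frac{2\sin\omega}{p}\,d\omega\,.
\end{align}
For $p_0=\sqrt2$, this is $1/\sqrt2>0$. For $p_0=\frac23$, we have $p''\le\frac73$ and so
$p\le\frac23+\frac76\,\omega^2$. Since $\sin\omega\ge\frac45\,\omega$, the integral is then at least
\begin{align}
 \frac45\cdot\frac67\,\log\Big(1+\frac{7\pi^2}{36}\Big)>\frac{24}{35}>\frac23\,.
\end{align}
Thus the final height is zero for some $p_0\in(\frac23,\sqrt2)$. This gives $\Gamma$, with
$k>\frac13$ and area $\frac12\int p\,(p+p'')=\pi/3$.

The function $v=p'$ satisfies $v''+(1+2/p^2)\,v=0$, $v(0)=0$ and $v'(0)>0$. Since $1+2/p^2<9$,
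Sturm comparison gives $v>0$ on $(0,\pi/3]$. Hence $p\le p(\pi/3)=\sqrt3\,q_0/2$. Suppose that
$q_0^2\le2$. Then $p^2\le\frac32$, so $1+2/p^2\ge\frac73>\frac94$, and
\begin{align}
 v'(\pi/3)=\int_0^{\pi/3}\Big(v''+\frac94\,v\Big)\sin\frac{3\omega}2\,d\omega<0\,.
\end{align}
This contradicts $v'=2/p-p>0$.
\end{proof}

Let $\cS$ consist of $\Gamma$ and its reflections in the axes, the segment
$[-q_0,q_0]\times\{0\}$, and the two rays $\{|x|\ge q_0,\ y=0\}$, each ray with multiplicity two.
We write $F(\cS)=\int_{\cS}\rho$.

The bound $k>\frac13$ makes the lens stable at fixed area. Given $q>0$ and a Lipschitz function
$u$ on $[0,1]$ with $u(1)=0$, consider the curve $\xi\mapsto(q\,\xi,u(\xi))$ and set
\begin{align}
 E(q,u)=\int_0^1\rho(q\,\xi,u)\,\sqrt{q^2+(u')^2}\,d\xi+\frac12\int_q^\infty\rho\,,\qquad
 A(q,u)=q\int_0^1u\,.
\end{align}
Let $(q_0,u_0)$ describe $\Gamma$, and let $E_0=E(q_0,u_0)$. This is a critical point of $E$,
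because $\phi=0$ and $\cos60^\circ=\frac12$. Note that
\begin{align}\label{e:FS}
 \frac14\,F(\cS)=E_0+\frac12\int_0^\infty\rho\,.
\end{align}

\begin{Lem}\label{l:stable}
There are $c,C>0$ so that if $|u'|\le2\,q_0$ and $|q-q_0|+\sup|u-u_0|\le c$, then
\begin{align}
 E(q,u)\ge E_0+c\,\big(|q-q_0|^2+\|u-u_0\|_{H^1}^2\big)-C\,\big(A(q,u)-\pi/3\big)^2\,.
\end{align}
\end{Lem}

\begin{proof}
A variation $(\dot q,\dot u)$ moves $\Gamma$ by $(\dot q\,\xi,\dot u)$. Its normal component $f$
determines it, since $\dot u(1)=0$ and $u_0'(1)\ne0$. The first variation of $A$ is
$\int_\Gamma f$. With primes denoting derivatives in arclength, the second variation of $E$ is
\begin{align}
 \cQ(f,f)=\int_\Gamma\Big((f')^2-\big(k^2+\tfrac12\big)f^2\Big)\,\rho+B_0\,f_0^2+B_1\,f_1^2\,,
\end{align}
where $f_0,f_1$ are the values at the two ends and $B_0,B_1$ are constants.

The torque is constant on $\Gamma$, so $k\,\rho$ is a constant $c_0>0$. Differentiating this
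twice gives $\rho^{-1}(\rho\,k')'+(k^2+\frac12)\,k=k$. Dilation has normal component $2k$. It
preserves the angles at both ends, so the first variation of $E$ at a dilate of $\Gamma$ has no
boundary terms. It follows that $\cQ(k,f)=-\int k\,f\,\rho$ for every $f$. Writing $f=k\,g$ and using
$\omega$ as the variable, we get
\begin{align}
 \cQ(f,f)=\cQ(k,k\,g^2)+\int_\Gamma k^2\,(g')^2\,\rho
 =c_0\int_0^{\pi/3}\big(k^2\,g_\omega^2-g^2\big)\,d\omega\,.
\end{align}
If $\int_\Gamma f=0$, then $\int g\,d\omega=0$ and so $\int g_\omega^2\ge9\int g^2$. Since
$k>\frac13$, the form $\cQ$ is positive definite on the kernel of $dA$.

Suppose now that the lemma fails at $(q_j,u_j)$ with $c=1/j$ and $C=j$. Let $\epsilon_j>0$ be
the distance from $(q_j,u_j)$ to $(q_0,u_0)$ in $\RR\times H^1$. We may assume that
$(\dot q_j,\dot u_j)=(q_j-q_0,u_j-u_0)/\epsilon_j$ converges to some $(\dot q,\dot u)$, weakly in
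$\RR\times H^1$ and uniformly. By Taylor's formula, $(E(q_j,u_j)-E_0)/\epsilon_j^2$ is the integral
of a quadratic form in $(\dot q_j,\dot u_j,\dot u_j')$. Its coefficients are bounded, and the
coefficient of $(\dot u_j')^2$ has a positive lower bound. Since this integral is less than $1/j$,
we must have $(\dot q,\dot u)\ne0$. As $(q_j,u_j)\to(q_0,u_0)$ uniformly, this forces $\epsilon_j\to0$. The coefficients therefore
converge in measure to those of $\frac12\cQ$, and lower semicontinuity gives $\cQ\le0$ at
$(\dot q,\dot u)$. Finally, $j\,(A(q_j,u_j)-\pi/3)^2=O(\epsilon_j^2)$, so $dA(\dot q,\dot u)=0$.
This is a contradiction.
\end{proof}

\subsection{Opening the double rays}

We next describe the networks on the left of Figure \ref{f:net}.

\begin{Def}\label{d:adm}
A network is \emph{admissible} if it is obtained by reflecting the following four curves in both axes:
\begin{itemize}
\item the segment from the origin to a junction $P=(x_P,0)$, where $x_P>0$;
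\item the \emph{cap}, from $P$ to a junction $Q=(q,h)$;
\item the \emph{arc}, from $Q$ to a point of the $y$-axis, called the top;
\item the \emph{wall}, from $Q$ to an endpoint.
\end{itemize}
The tangents to the cap, the arc and the wall are required to have angles $\theta+\frac\pi3$,
$\theta+\frac{2\pi}3$ and $\theta$. Here $\theta$ is a continuous function on their union, with
$\theta=0$ at $P$, $\theta=\frac\pi3$ at the top, and $0\le\theta\le\frac\pi3$.
\end{Def}

Extend the arc by the segment of slope $-\sqrt3$ from $Q$ to $(\bar q,0)$, where
$\bar q=q+h/\sqrt3$. The result is a graph with slopes in $[-\sqrt3,0]$, which we describe by
$(\bar q,u)$ as above. Set
\begin{align}
 D(\Sigma)=h+|\bar q-q_0|+\sup|u-u_0|\,.
\end{align}
The cap is a graph over $0\le y\le h$. The arc and the wall are graphs over the $x$-axis that lie
in $\{y\ge h\}$, on opposite sides of $x=q$. So $\Sigma$ is embedded when $D$ is small. It then has
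two congruent bounded regions, each with four corners.

The next proposition is where $q_0^2>2$ is used.

\begin{Pro}\label{p:min}
There are $c,D_0>0$ so that if $\Sigma$ is admissible, $D(\Sigma)\le D_0$ and each bounded region
has area $2\pi/3$, then
\begin{align}
 F(\Sigma)\ge F(\cS)+c\,D(\Sigma)^2\,.
\end{align}
\end{Pro}

\begin{proof}
Arclength is at least $|dr|$, so the wall and its endpoint contribute to $F$ at least
\begin{align}\label{e:wall}
 \int_{|Q|}^\infty\rho=\int_q^\infty\rho-\rho(q)\,\frac{h^2}{2q}+O(h^4)\,.
\end{align}
The cap is a graph $x(y)$ with $|x'|\le1/\sqrt3$ and $x(h)=q$. Put $v=x'-1/\sqrt3$. On the cap,
\begin{align}
 \sqrt{1+(x')^2}\ge\frac{x'}2+\frac{\sqrt3}2+c\,v^2\,,\qquad
 \Big|x(y)-q+\frac{h-y}{\sqrt3}\Big|\le\int_0^h|v|\,,
\end{align}
and $\rho(x,y)=\rho(x)+O(h^2)$. Therefore,
\begin{align}\label{e:cap}
 \int_{\rm cap}\rho&\ge\frac12\int_{x_P}^q\rho
 +\frac{\sqrt3}2\int_0^h\rho\Big(q-\frac{h-y}{\sqrt3}\Big)\,dy
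 +c\int_0^hv^2-C\,h\int_0^h|v|-C\,h^3\notag\\
 &\ge\frac12\int_{x_P}^q\rho+\rho(q)\,\Big(\frac{\sqrt3\,h}2+\frac{q\,h^2}8\Big)-C\,h^3\,.
\end{align}
On the segment that extends the arc, arclength equals $\frac12\,dx+\frac{\sqrt3}2\,|dy|$. The same
expansion gives
\begin{align}\label{e:ext}
 E(\bar q,u)=\int_{\rm arc}\rho+\frac12\int_q^\infty\rho
 +\rho(q)\,\Big(\frac{\sqrt3\,h}2-\frac{q\,h^2}8\Big)+O(h^3)\,.
\end{align}
The edge on the $x$-axis contributes $\frac12\int_0^{x_P}\rho$ to $\frac14F$. Combining this with
\eqref{e:wall}, \eqref{e:cap}, \eqref{e:ext} and \eqref{e:FS}, we obtain
\begin{align}\label{e:key}
 \frac14\,\big(F(\Sigma)-F(\cS)\big)\ge E(\bar q,u)-E_0+\rho(q)\,\frac{q^2-2}{4\,q}\,h^2-C\,h^3\,.
\end{align}
By Lemma \ref{l:lens}, the coefficient of $h^2$ has a positive lower bound when $D_0$ is small.
Since $A(\bar q,u)=\pi/3+O(h^2)$, Lemma \ref{l:stable} completes the proof.
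\end{proof}

\section{Applications to network flow}

\subsection{Effective uniqueness}

Under the rescaled flow, an endpoint $z$ moves with velocity $z/2$. So, for any smooth function
$\zeta$ on $\RR^2$,
\begin{align}\label{e:evolve}
 \frac d{dt}\int_{\Sigma_t}\zeta\,\rho
 =\int_{\Sigma_t}\big(\langle\nabla\zeta,\phi\rangle-\zeta\,|\phi|^2\big)\,\rho
 +\frac12\sum_z\zeta(z)\,\rho(z)\,\langle z,e\rangle\,.
\end{align}
Taking $\zeta=1$ gives Huisken's formula in the form
\begin{align}\label{e:huisken}
 \frac d{dt}\Big(\int_{\Sigma_t}\rho+\sum_z\int_{|z|}^\infty\rho\Big)\le-\int_{\Sigma_t}|\phi|^2\,\rho\,.
\end{align}
Applied to the rescaling about $(x_0,s+R^2)$, this gives
$\Length(N_s\cap B_R(x_0))\le\Lambda\,R$ for all $s$, $x_0$ and $R$. Thus every rescaling of the flow
lies in $\cN(\Lambda)$, where $\Lambda$ depends only on the number of edges and on
$\sup_{x_0,R}\Length(N_0\cap B_R(x_0))/R$.

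If $|z|\ge2$, then $\frac d{dt}\rho(z)\le-\rho(z)$. So, if there are no endpoints in
$B_2\setminus\{0\}$, then
\begin{align}\label{e:mono}
 \frac d{dt}\,F(\Sigma_t)\le-\delta(\Sigma_t)^2\,.
\end{align}

\begin{proof}[Proof of Theorem \ref{t:close}]
By Theorem \ref{t:loj} and \eqref{e:mono}, Lemma \ref{l:length} applies with
$\delta(t)=\delta(\Sigma_t)$. If $|\zeta|+|\nabla\zeta|\le1$, then the right side of
\eqref{e:evolve} is bounded in absolute value by $C\,\delta+\delta^2$. Hence
\begin{align*}
 \dist(\Sigma_t,\Sigma_{t_1})\le\int_{t_1}^{t_2}(C\,\delta+\delta^2)\le C\,|\log\gamma|^{-\eta}+\gamma\,,
\end{align*}
and the last term can be absorbed in the one before it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unique}]
For large $t$, there are no endpoints in $B_2\setminus\{0\}$, so $F(\Sigma_t)$ decreases to a
limit. By Theorem \ref{t:close}, $\Sigma_t$ is Cauchy with respect to $\dist$ as $t\to\infty$.
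\end{proof}

By \eqref{e:mono}, there are $t_j\to\infty$ with $\delta(\Sigma_{t_j})\to0$. Along these times the
curvature is locally bounded in $L^2$, so the edges subconverge locally in $C^1$. Any unbounded
limit curve has zero torque by \eqref{e:torque}, so it lies on a line through the origin. Also,
Theorem \ref{t:loj} gives
\begin{align}\label{e:limit}
 \lim_{t\to\infty}F(\Sigma_t)\in\cD\,.
\end{align}

\subsection{The counterexample}

We will use two known results on embedded network flows.
\begin{enumerate}
\item[(E)] An embedded network has a unique maximal flow on an interval $[0,T^*)$. If
$T^*<\infty$, then either the curvature is unbounded or the length of some edge is not bounded
away from zero as $s\to T^*$. See \cite{MNPS,GMP}.
\item[(R)] Suppose that the lengths of the edges are bounded away from zero. Suppose also that
a blowup at $(x_0,T^*)$ is empty or is, with multiplicity one, a line, three rays at $120^\circ$,
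or (if $x_0$ is an endpoint) one ray. Then the curvature stays bounded near $x_0$. See \cite{W},
\cite[Theorem 1.3]{INS} and \cite{MNPS}.
\end{enumerate}

We also need the maximum principle on networks. Call a function \emph{caloric} if it satisfies
the heat equation along the normal motion of the edges, is continuous at the junctions, and has
outgoing derivatives that add up to zero there. If such a function has a spatial maximum at a
junction, then all three derivatives vanish. So the usual proof of the weak maximum principle
applies. The coordinate $y$ is caloric. So is the tangent angle, once constants are added on the
edges to make it continuous, as observed in \cite{INS}. Indeed, its outgoing derivatives at a
junction with velocity $V$ are $\langle V,Je_i\rangle$, and $\sum e_i=0$. At a fixed endpoint, its
derivative is zero.

\begin{proof}[Proof of Theorem \ref{t:two}]
Given a small $h_0>0$, let $N_0$ be the following admissible network. The arc is
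$\Gamma+(0,h_0)$, the cap is the segment from $(q_0-h_0/\sqrt3,0)$ to $(q_0,h_0)$, and the wall is the
horizontal segment from there to $(1/h_0,h_0)$. The four endpoints lie on a circle about the origin.
Let $N_s$, $s\in[0,T^*)$, be the maximal flow.

By uniqueness, the flow keeps both symmetries. Hence the caloric function $\theta$ keeps its
values $0$ at $P$ and $\pi/3$ at the top. By the maximum principle, $0\le\theta\le\pi/3$, so $N_s$ stays
admissible. By the Gauss-Bonnet theorem, each bounded region loses area at the rate
$2\pi-4\cdot\frac\pi3=\frac{2\pi}3$. Define $T$ so that the initial area is $\frac{2\pi}3\,T$, and
let $\Sigma_t$, $t\ge t_0=-\log T$, be the rescaled flow about $(0,T)$. Its bounded regions have area
exactly $2\pi/3$.

As $h_0\to0$, we have $T\to1$, $D(\Sigma_{t_0})\to0$ and $F(\Sigma_{t_0})\to F(\cS)$. The
constant $\Lambda$, and with it the finite set $\cD$, can be chosen independently of $h_0$. With
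$c,D_0$ from Proposition \ref{p:min} and $D_0$ small, fix $h_0$ so small that
\begin{align}\label{e:choice}
 D(\Sigma_{t_0})<D_0\,,\qquad F(\Sigma_{t_0})<F(\cS)+c\,D_0^2\,,\qquad
 \cD\cap\big(F(\cS),F(\Sigma_{t_0})\big]=\emptyset\,.
\end{align}

\vskip1mm
\noindent{\bf Step 1}: \emph{The flow stays close to $\cS$.}
The function $D(\Sigma_t)$ is continuous and $F(\Sigma_t)$ is non-increasing. By Proposition
\ref{p:min} and \eqref{e:choice}, $D(\Sigma_t)$ cannot reach $D_0$. Therefore, for
$s<\min\{T,T^*\}$, the flow is embedded and
\begin{align}\label{e:trapped}
 c\,D(\Sigma_t)^2\le F(\Sigma_t)-F(\cS)<c\,D_0^2\,.
\end{align}

\vskip1mm
\noindent{\bf Step 2}: \emph{There is no singularity before time $T$.}
Suppose that $T^*<T$, and work with the unrescaled flow. By \eqref{e:trapped}, the height of the
top and the lengths of all edges other than the caps have positive lower bounds on $[0,T^*)$.

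To bound the caps from below, we compare $\theta$ with $y$. Both vanish at $P$. For a large
constant $K$, we have $\theta\le K\,y$ at time zero, and at all times at the top and at the endpoint.
The maximum principle gives $\theta\le K\,y$ on the cap, the arc and the wall. Along the wall,
the derivative of $y$ in arclength is $\sin\theta\le K\,y$. The wall ends at height $h_0$, and the
total length is non-increasing. So the height of $Q$ satisfies
\begin{align}
 h\ge h_0\,\exp\big(-K\,\Length(N_0)\big)>0\,.
\end{align}

It follows that all edge lengths, and all distances between edges with no common junction, are
bounded below. Every edge is a uniformly Lipschitz graph. By Definition \ref{d:adm}, the three
edges at a junction lie in cones with vertex there that are $60^\circ$ apart. Consider a blowup at any point at
time $T^*$, taken along times with $\delta\to0$. It is either empty, a single complete curve, three
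unbounded curves from one junction, or one unbounded curve from an endpoint, and it has
multiplicity one. Unbounded limit curves are straight, so (R) applies at every point. Thus the
curvature is bounded, contradicting (E).

So $T^*\ge T$. By \eqref{e:trapped}, the bounded regions shrink to the origin as $s\to T$, and $T$ is
the first singular time.

\vskip1mm
\noindent{\bf Step 3}: \emph{The blowup is $\cS$.}
By \eqref{e:limit}, \eqref{e:choice} and \eqref{e:trapped}, we have $F(\Sigma_t)\to F(\cS)$ and then
$D(\Sigma_t)\to0$. Take $t_j\to\infty$ with $\delta(\Sigma_{t_j})\to0$. The arc converges in $C^1$ to
$\Gamma$ and the cap shrinks to $(q_0,0)$. The wall converges to an unbounded graph that starts at
$(q_0,0)$ and lies on a line through the origin. So it converges to the ray
$\{x\ge q_0,\ y=0\}$, and so does its reflection in the $x$-axis. The same happens on the left. Thus
$\Sigma_{t_j}\to\cS$, and Theorem \ref{t:unique} gives $\Sigma_t\to\cS$.
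\end{proof}

\subsection{Further applications}

As in \cite{CM2}, the effective theorem also applies to rescalings whose centers move.

\begin{Cor}
Let $\Sigma$ be the blowup of a network flow at $(x_0,T)$, where $x_0$ is not an endpoint. Suppose
that $x_i\to x_0$, $s_i\uparrow T$, $\mu_i\to0$ and $\mu_i^{-1}(N_{s_i}-x_i)\to\Sigma'$ as measures. If
$\int_{\Sigma'}\rho=\int_\Sigma\rho$, then $\Sigma'=\Sigma$.
\end{Cor}

\begin{proof}
Fix $s$ close to $T$ and let $t=-\log(T-s)$. Rescale about $(x_i,s_i+\mu_i^2)$ and apply Theorem
\ref{t:close} between the slices that correspond to $s$ and $s_i$. Letting $i\to\infty$ gives
$\dist(\Sigma',\Sigma_t)\le C\,|\log\gamma|^{-\eta}$ whenever
$F(\Sigma_t)-\int_\Sigma\rho<\gamma\le\frac12$. Now let $s\to T$ and $\gamma\to0$.
\end{proof}

Finally, Theorem \ref{t:close} can be used as $t\to-\infty$. If an ancient network flow without
endpoints has bounded length ratios, then $F(\Sigma_t)$ has a finite limit at $-\infty$. So the
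flow has a unique blowdown, whatever its multiplicity.

\end{document}
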